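\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{propDL}{Property DL}
\newtheorem*{propG}{Property $\mathcal G(E)$}
\newtheorem*{known}{Consequences of Property DL}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\e{\mathrm e}
\renewcommand\d{\mathrm d}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
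\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\La{\Lambda}
\newcommand\eps{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\scal}[1]{\left\langle #1\right\rangle}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\pa}[1]{\left(#1\right)}
\newcommand{\up}[1]{^{(#1)}}

\begin{document}

\title[The random XXZ spin chain at arbitrary disorder]{Localization and spreading of information in the random XXZ spin chain at arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the random XXZ spin chain in the Ising phase, for arbitrary anisotropy $\Delta>1$ and arbitrary disorder $\lambda>0$. We prove localization and a logarithmic light cone in every bounded energy window, and pure point spectrum for the infinite chain. We also prove droplet localization in the whole droplet spectrum, its upper endpoint included. It follows that the time-uniform non-spreading of information of Elgart, Klein and Stolz holds in the window $[0,2(1-\frac1\Delta)]$ for all parameters. We show that it fails in every larger window. The earlier localization results for this chain require strong disorder or strong anisotropy.
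\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the XXZ spin chain in a random longitudinal field, in the Ising phase. We show that its known low energy localization properties are present as soon as there is any disorder, and we determine the energy windows in which information does not spread.

A single particle in a one-dimensional random potential is localized at all energies, however weak the potential \cite{KS,AWbook}. Results at every disorder have recently been announced for one-particle models that are not accessible to transfer matrices \cite{JS,OAI}; we make no use of them. For a fixed number of interacting particles, localization was proved in perturbative regimes, such as strong disorder or weak interaction, with thresholds that depend on the number of particles \cite{CS,AW}.

In the XXZ chain the particles are the down spins, and a bounded energy window contains states with arbitrarily many of them. Let $\Delta$ be the anisotropy, $\lambda$ the disorder, and $\Theta_0=1-\frac1\Delta$ the gap above the ground state. Localization in the droplet spectrum $[\Theta_0,2\Theta_0)$ is due to Beaud and Warzel \cite{BW} and to Elgart, Klein and Stolz \cite{EKS1}. The estimate in \cite{EKS1} holds on $[\Theta_0,(2-\delta)\Theta_0]$, $0<\delta<1$, when
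\begin{equation}\label{oldDL}
\lambda\sqrt{\delta(\Delta-1)}\,\min\set{1,\delta(\Delta-1)}\quad\text{is sufficiently large.}
\end{equation}
In \cite{EKS2} the same authors took this estimate as a hypothesis, called Property DL. From it they derived non-spreading of information, zero-velocity Lieb--Robinson bounds and dynamical clustering. They also showed that Property DL cannot extend beyond $2\Theta_0$.

Elgart and Klein later reached an arbitrary window $[0,E]$. They proved localization and slow propagation of information for finite chains \cite{EK1,EK2}, and then pure point spectrum \cite{EK3} and a logarithmic light cone \cite{EK4} for the infinite chain. These papers assume
\begin{equation}\label{oldEK}
\Delta\ge\Delta_0>1,\qquad\lambda\ge\lambda_0>0,\qquad\lambda\Delta^2\ge D(E,\Delta_0,\lambda_0).
\end{equation}
To our knowledge they contain the strongest results available for this model.

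We remove both \eqref{oldDL} and \eqref{oldEK}. For all $\Delta>1$ and $\lambda>0$ we prove localization in every window (Theorem~\ref{thmloc}), Property DL on the closed interval $[\Theta_0,2\Theta_0]$ (Theorem~\ref{thmDL}), and a logarithmic light cone in every window (Theorem~\ref{thmcone}). The theorems of \cite{EKS2} thus become unconditional for the random chain. We also prove that time-uniform non-spreading itself, and not only its sufficient condition DL, breaks down above $2\Theta_0$ (Theorem~\ref{thmopt}).

The main new step is Lemma~\ref{lemsoft}, which gives an initial length scale estimate without a small parameter. Place an absorber far to the right of a configuration, and reveal the field from left to right. A bounded holomorphic function of the diagonal Green function then generates a martingale, so there is a site at which the martingale hardly depends on the field. By analyticity it hardly changes when the field at that site is given a large imaginary value. Such a value cuts the chain, for all particles at once. Hence little can reach the absorber.

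The lemma is related in spirit to Kotani's use of determinism \cite{Kot} and to the barrier arguments in \cite{SS,Bou}. The scheme around it is adapted from earlier work. It uses fractional moments and finite volume criteria \cite{AM,ASFH}. The separate treatment of clustered and non-clustered configurations, leading to a quadratic recursion, comes from \cite{AW}. The induction on the energy comes from \cite{EK1}. For the light cone we borrow from \cite{EK2,EK4} the ideas of cutting the chain in empty regions and of trading volume for time. The mechanism behind Theorem~\ref{thmopt} is the dephasing described in the physics literature \cite{SPA}.

Our constants depend on the energy window and on the parameters, and we do not track this dependence. Nothing is claimed about states of positive energy density.

Section~\ref{secmodel} contains the definitions and the theorems, and Section~\ref{secprel} some a priori estimates. The four theorems are proved, in the order stated, in Sections~\ref{secloc}--\ref{secopt}. Appendix~\ref{appfilter} constructs a filter function.

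\section{Model and results}\label{secmodel}

Let $\cN_i=\frac12(1-\sigma_i^z)$. The random XXZ spin chain has the Hamiltonian
\begin{gather*}
H=\sum_{i\in\Z}h_{i,i+1}+\lambda\sum_{i\in\Z}\omega_i\cN_i,\\
h_{i,i+1}=\tfrac14\pa{1-\sigma_i^z\sigma_{i+1}^z}-\tfrac1{4\Delta}\pa{\sigma_i^x\sigma_{i+1}^x+\sigma_i^y\sigma_{i+1}^y}.
\end{gather*}
Our only assumptions, in force throughout, are:
\begin{enumerate}[(i)]
\item $\Delta>1$ and $\lambda>0$;
\item the $\omega_i$ are independent, and their common law $\mu$ has a bounded density $\rho$, with $\set{0,1}\subset\supp\mu\subset[0,1]$.
\end{enumerate}

A \emph{configuration} is a finite set $x\subset\Z$, the positions of the particles. The corresponding product vector is $\delta_x$, and $\psi_0=\delta_\emptyset$ is the vacuum. For $U\subset\Z$ the vectors $\delta_x$, $x\subset U$, are an orthonormal basis of $\cH_U$. Those with $\abs x=N$ span the $N$-particle \emph{sector}. The operator $H$ acts on $\cH_\Z$ as the direct sum of its restrictions to the sectors, which are bounded. We write $d_H$ for the Hausdorff distance between nonempty configurations.

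Fix $\beta\ge\frac12\Theta_0$, where $\Theta_0=1-\frac1\Delta$. As in \cite{EKS2}, the finite chain on $[-L,L]$ is
\[
H\up L=\sum_{i=-L}^{L-1}h_{i,i+1}+\lambda\sum_{i=-L}^L\omega_i\cN_i+\beta(\cN_{-L}+\cN_L).
\]
Unless we say otherwise $L$ is finite; $L=\infty$ stands for $H$ on $\Z$. For $U\subset[-L,L]$ let
\begin{equation}\label{HU}
H_U=\sum_{i\in U}v_i\cN_i-\sum_{\set{i,i+1}\subset U}\pa{\cN_i\cN_{i+1}+\tfrac1{2\Delta}(\sigma_i^+\sigma_{i+1}^-+\sigma_i^-\sigma_{i+1}^+)},
\end{equation}
where $\sigma^\pm=\frac12(\sigma^x\pm i\sigma^y)$ and $v_i=1+\lambda\omega_i+(\beta-\frac12)\chi_{\set{\pm L}}(i)$. Then $H_{[-L,L]}=H\up L$, and each bond term in \eqref{HU} has norm one. We put $P_\nu^U=\chi_{\set\nu}(H_U)$ and $P^U_{\le E}=\chi_{[0,E]}(H_U)$, dropping $U$ when it is clear from the context.

For a set $S$ of sites, $[S]_r$ consists of the sites of the chain under consideration at distance at most $r$ from $S$. We let $P_+\up S=\prod_{i\in S}(1-\cN_i)$ and $P_-\up S=1-P_+\up S$.

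\begin{theorem}[Localization in every energy window]\label{thmloc}
For every $E\ge0$ there are $C,p,m>0$ such that, for all $L$, all intervals $\La\subset[-L,L]$, $u\in\La$ and $r\ge0$,
\begin{equation}\label{QL}
\E\Big(\sum_{\nu\le E}\norm{\cN_uP_\nu^\La P_+\up{[u]_r}}_1\Big)\le C\abs\La^p\e^{-mr}.
\end{equation}
For every $N\ge1$ there are $C_N,m_N>0$ such that the infinite chain satisfies
\begin{equation}\label{dynN}
\E\Big(\sup_{t\in\R}\abs{\scal{\delta_y,\e^{-itH}\delta_x}}\Big)\le C_N\e^{-m_Nd_H(x,y)}\quad\text{for }\abs x=\abs y=N.
\end{equation}
Almost surely, the entire spectrum of $H$ is pure point.
\end{theorem}

Here $\norm{\ }_1$ is the trace norm. A local observable $X$ comes with a finite interval $\cS_X$ that supports it. We write $\tau_t(X)=\e^{itH\up L}X\e^{-itH\up L}$, and $X_I=\chi_I(H\up L)X\chi_I(H\up L)$ for an energy interval $I$. The hypothesis of \cite{EKS2} is the following.

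\begin{propDL}
For some $\Theta_1>\Theta_0$ and $C,m>0$, with $I=[\Theta_0,\Theta_1]$,
\[
\E\Big(\sup_{\abs g\le\chi_I}\norm{\cN_ig(H\up L)\cN_j}_1\Big)\le C\e^{-m\abs{i-j}}\quad\text{for all $L$ and }i,j\in[-L,L].
\]
\end{propDL}

\begin{known}[{\cite[Theorems 2.1--2.3]{EKS2}}]
If Property DL holds, then $\Theta_1\le2\Theta_0$. Moreover, for every local observable $X$ and $\ell\ge1$ there are random observables $X_\ell(t)$, supported in $[\cS_X]_\ell$, with
\begin{equation}\label{nonspread}
\E\Big(\sup_{t\in\R}\norm{\pa{X_\ell(t)-\tau_t(X)}_{[0,\Theta_1]}}_1\Big)\le C\norm X\e^{-m\ell/16},
\end{equation}
and any two local observables satisfy
\begin{equation}\label{zeroLR}
\E\Big(\sup_{t\in\R}\norm{[\tau_t(X_I),Y_I]}_1\Big)\le C\norm X\norm Y\e^{-m\dist(\cS_X,\cS_Y)/8}.
\end{equation}
The constants do not depend on $L$.
\end{known}

\begin{theorem}[Droplet localization]\label{thmDL}
Property DL holds with $\Theta_1=2\Theta_0$.
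\end{theorem}

\begin{corollary}[Non-spreading of information]\label{cornon}
For all $\Delta>1$ and $\lambda>0$, the estimates \eqref{nonspread} and \eqref{zeroLR} hold with $\Theta_1=2\Theta_0$.
\end{corollary}

The other consequences of Property DL in \cite{EKS2} follow in the same way. At higher energies we have a bound that is effective up to exponentially long times.

\begin{theorem}[Slow spreading of information]\label{thmcone}
For every $E\ge0$ there are $C,m>0$ with the following property. Let $L\in\N\cup\set\infty$, let $X$ be a local observable, and let $\ell\ge1$. There are random observables $X_\ell(t)$, supported in $[\cS_X]_\ell$, such that $\norm{X_\ell(t)}\le C\norm X$ and, for all $T\ge0$,
\begin{equation}\label{cone}
\E\Big(\sup_{\abs t\le T}\norm{\pa{X_\ell(t)-\tau_t(X)}_{[0,E]}}\Big)\le C\norm X(1+T)\e^{-m\ell}.
\end{equation}
\end{theorem}

Under \eqref{oldEK}, a bound of this type for each fixed $t$ is the main result of \cite{EK4}. The essential gain is the removal of \eqref{oldEK}. In addition, the supremum over time is inside the expectation, $X_\ell(t)$ is bounded uniformly in $t$, and $C$ does not depend on the size of $\cS_X$.

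Some dependence on time is unavoidable above the droplet spectrum.

\begin{theorem}[Optimality of the non-spreading window]\label{thmopt}
Let $E>2\Theta_0$. There is $c>0$ such that, for all $\ell\in\N$ and $0<A<\infty$,
\begin{equation}\label{opt}
\liminf_{L\to\infty}\E\Big(\sup_{t\in\R}\,\inf_Y\norm{\pa{Y-\tau_t(\sigma_0^x)}_{[0,E]}}\Big)\ge c,
\end{equation}
where $Y$ runs over the observables supported in $[-\ell,\ell]$ with $\norm Y\le A$.
\end{theorem}

The observables constructed in \cite[Section 5]{EKS2} have norm at most $3\norm X$. Thus, for all $\Delta>1$ and $\lambda>0$, time-uniform non-spreading with bounded approximants holds in $[0,E]$ if and only if $E\le2\Theta_0$.

From now on $C,c,p$ are positive constants that may change from line to line. They depend only on $\Delta,\lambda,\mu,\beta$ and the energy $E$.

\section{Preliminaries}\label{secprel}

The estimates in this section are variants of ones in \cite{AENSS,AW,BW,EKS1,EK1}. We prove them in the form we need.

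\subsection{Combes--Thomas estimates and counting}

Here $L=\infty$ is allowed. Let $W(x)$ be the number of clusters (maximal intervals) of $x$, and let $V(x)=\sum_{i\in x}\omega_i$. Functions of the configuration are identified with multiplication operators. Two configurations are \emph{adjacent} if they differ by one nearest neighbor hop. A bounded real function $f$ is \emph{admissible} if $\abs{f(x)-f(y)}\le1$ for adjacent $x,y$. Fix $\gamma\in(0,1]$ with $\cosh\gamma\le\frac12(1+\Delta)$.

\begin{lemma}\label{lemCT}
Let $f$ be admissible. In every sector,
\begin{equation}\label{lower}
H_U\ge\Theta_0W+\lambda V,\qquad\Rea\pa{\e^{\gamma f}H_U\e^{-\gamma f}}\ge\tfrac12\Theta_0W+\lambda V.
\end{equation}
Let $E>-1$, and let $\cB$ be a set containing all configurations $x\subset U$ of the sector with $\frac12\Theta_0W(x)+\lambda V(x)<E+1$. Then $\hat H=H_U+(E+1)\chi_\cB$ satisfies $\hat H\ge E+1$ and
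\begin{align}
\norm{\e^{\gamma f}(\hat H-z)^{-1}\e^{-\gamma f}}&\le1&&\text{for }z\le E,\label{CTres}\\
\norm{\e^{\gamma f}P^U_{\le E}}&\le E+1&&\text{if $f=0$ on }\cB.\label{CTproj}
\end{align}
\end{lemma}

\begin{proof}
Let $n(x)=\abs{x\cap\set{\pm L}}$. The diagonal entry of $\Rea(\e^{\gamma f}H_U\e^{-\gamma f})$ at $x$ is $W(x)+(\beta-\frac12)n(x)+\lambda V(x)$. Its row has at most $2W(x)-n(x)$ other nonzero entries, each of modulus at most $\frac{\cosh\gamma}{2\Delta}$. As $\beta\ge\frac12\Theta_0$, this symmetric matrix is bounded below by $(1-\frac{\cosh\gamma}\Delta)W+\lambda V$. This bound, and the same one with $\gamma=0$, give \eqref{lower}.

Consequently $\Rea(\e^{\gamma f}\hat H\e^{-\gamma f})\ge E+1$. This yields \eqref{CTres} and $\|\e^{\gamma f}\e^{-t\hat H}\e^{-\gamma f}\|\le\e^{-t(E+1)}$ for $t\ge0$. Differentiating $\e^{-t\hat H}\e^{tH_U}P^U_{\le E}$ we find
\[
P^U_{\le E}=(E+1)\int_0^\infty\e^{-t\hat H}\chi_\cB\,\e^{tH_U}P^U_{\le E}\,\d t,
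\]
and \eqref{CTproj} follows.
\end{proof}

Taking $f(x)=(r-\dist(S,x))_+$ in \eqref{lower}, we obtain
\begin{equation}\label{heat}
\norm{P_-\up S\e^{-tH_U}P_+\up{[S]_r}}\le\e^{-\gamma r}\quad\text{for }t\ge0.
\end{equation}
This remains true when $H_U$ acts on a larger chain, as one sees by freezing the particles outside $U$.

Given $E>-1$, put
\[
k=\lceil2(E+1)/\Theta_0\rceil,\qquad\cX=\set{x:\ 1\le W(x)\le k}.
\]
In a sector with $N\ge1$ we may take $\cB=\cX$ in Lemma~\ref{lemCT}. A configuration is determined by the endpoints of its clusters, so a finite set $S$ contains at most $\abs S^{2k}$ elements of $\cX$. In particular, in such a sector $H_U$ has at most $\abs U^{2k}$ eigenvalues below $E+1$.

Let $\cE(S,n)$ be the event that $\lambda V(x)\ge E+1$ for all $x\in\cX$ with $x\subset S$ and $\abs x\ge n$. Since $\PP\set{\lambda V(x)<E+1}\le\e^{E+1}(\E\,\e^{-\lambda\omega_0})^{\abs x}$, we have
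\begin{equation}\label{LD}
\PP\pa{\cE(S,n)}\ge1-C\abs S^{2k}\e^{-cn}.
\end{equation}
On $\cE(U,N)$ we may take $\cB=\emptyset$ in the $N$-particle sector of $\cH_U$.

For $U\subset\La$, let $\partial U$ be the set of sites of $U$ with a neighbor in $\La\setminus U$. Regard $\psi\in\cH_U$ as a vector of $\cH_\La$ without particles outside $U$. Then
\begin{equation}\label{leak}
H_\La\psi=H_U\psi+\xi,\qquad\norm\xi\le\sum_{u\in\partial U}\norm{\cN_u\psi},
\end{equation}
where $\xi$ collects the terms in which one particle hops from $\partial U$ to $\La\setminus U$.

\subsection{Spectral averaging}

For finite $U$, let $G_U(z)=(H_U-z)^{-1}$ on the orthogonal complement of the vacuum. For a given real $z$ it exists almost surely, because the determinant is a nonzero polynomial in $\omega$. We write $G_U(x,y)=\scal{\delta_x,G_U(z)\delta_y}$. The average over $\omega_S=(\omega_i)_{i\in S}$ is denoted by $\E_S$.

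\begin{lemma}\label{lemav}
Let $S\subset U$ with $\abs S\le2$, and let $\phi,\psi\in\Ran P_-\up S$ be independent of $\omega_S$. For $z\in\R$ and $0<s<1$, almost surely,
\begin{equation}\label{apriori}
\E_S\abs{\scal{\phi,G_U(z)\psi}}^s\le C_s\norm\phi^s\norm\psi^s.
\end{equation}
In particular $\E\abs{G_U(x,y)}^s\le C_s$ for nonempty $x,y$. If $\alpha:\R\to\Ran\cN_u$ is measurable and independent of $\omega_u$, then
\begin{equation}\label{specav}
\E_{\set u}\sum_\nu\norm{P^U_\nu\alpha(\nu)}^2\le C\int_\R\norm{\alpha(z)}^2\d z.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Ima z>0$ and $\norm\phi=1$. The function $F=\scal{\phi,G_U(z)\phi}$ is bounded and holomorphic, with $\Ima F>0$, when the variables $\omega_S$ range over the lower half-plane. When all of them equal $-i$,
\[
\Ima F\ge\lambda\norm{P_-\up SG_U(z)\phi}^2\ge\lambda\abs F^2,
\]
so there $\abs F\le\lambda^{-1}$. The positive functions $\Ima F$ and $\Rea(-iF)^s\ge\cos(\frac{\pi s}2)\abs F^s$ are harmonic in each variable. Also, $\mu$ is bounded by a multiple of the harmonic measure seen from $-i$. Therefore $\E_S\abs F^s\le C_s$ and $\E_S\Ima F\le C$.

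The first bound gives \eqref{apriori}, by Fatou's lemma and polarization. The second shows that the matrix-valued measure $I\mapsto\E_{\set u}\cN_u\chi_I(H_U)\cN_u$ has a density bounded by $C$, which gives \eqref{specav}.
\end{proof}

\section{Localization in every energy window}\label{secloc}

Fix $s=\frac14$. We will show that the following statement holds for every $E$.

\begin{propG}
There are $C,p,c>0$ such that, for all $L$, all intervals $\La\subset[-L,L]$, $u\in\La$, $r\ge0$ and real $z\le E$,
\[
\E\norm{\cN_uG_\La(z)P_+\up{[u]_r}}^s\le C\abs\La^p\e^{-cr}.
\]
\end{propG}

For $z\le-1$ the norm is at most $\e^{-\gamma r}$, by integration of \eqref{heat}. So $\cG(-1)$ holds. In the next three subsections we fix $E>-1$, assume $\cG(E-\Theta_0)$, and prove $\cG(E)$.

We work in a sector with $N\ge1$ particles. All configurations have $N$ particles and lie in an interval $\La$. The estimates are uniform in $L$, $\La$ and $z\le E$. The letter $K$ denotes a quantity of the form $CN^p$; the constants $C,c,p$ never depend on $N$. For $x,y\in\cX$ and $u\in\La$ put
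\[
g_\La(x,y)=\E\abs{G_\La(x,y)}^s,\qquad b_\La(x,u)=\E\norm{\cN_uG_\La\delta_x}^s.
\]
Note that $g_\La$ is symmetric. For $x\in\cX$ we have $\abs{[x]_r}\le N+2kr$, and hence
\begin{equation}\label{count}
\#\set{y\in\cX:\ y\subset[x]_r}\le K(1+r)^{2k}.
\end{equation}

Let $\hat G=\hat G(z)=(H_\La+(E+1)\chi_\cX-z)^{-1}$. For sets $\cA,\cA'$ of configurations, let $d_H(\cA,\cA')$ be the least distance between their elements. The function $d_H(\cdot,\cA')$ is admissible, so
\begin{equation}\label{Ghat}
\|\chi_\cA\hat G\chi_{\cA'}\|\le\e^{-\gamma d_H(\cA,\cA')}.
\end{equation}
The resolvent identity $G_\La=\hat G+(E+1)\hat G\chi_\cX G_\La$ now gives
\begin{equation}\label{reduce}
\norm{\chi_\cA G_\La\delta_x}\le\e^{-\gamma d_H(x,\cA)}+C\sum_{y\in\cX}\e^{-\gamma d_H(y,\cA)}\abs{G_\La(y,x)}.
\end{equation}

\subsection{Configurations of large diameter}

The induction hypothesis enters only through the next lemma.

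\begin{lemma}\label{lemwide}
For $x,y\in\cX$ we have $g_\La(x,y)\le K\e^{-c\min\set{d_H(x,y),\,\diam x}}$.
\end{lemma}

\begin{proof}
Let $r=\lfloor\frac1{8k}\min\set{d_H(x,y),\diam x}\rfloor$. By \eqref{apriori} we may assume $r\ge1$. The set $U=[x]_r\subset\La$ has at most $k$ components, and each of them meets $x$. The at most $2k$ sites of $\partial U$ are at distance $r$ from $x$. We claim that
\begin{equation}\label{escape}
\E\norm{\cN_uG_U\delta_x}^s\le K\e^{-cr}\quad\text{for }u\in\partial U.
\end{equation}

Suppose that $U$ is connected. Then $N+2kr\ge\abs U>8kr$, so $N\ge r$. On $\cE(U,N)$ the norm in \eqref{escape} is at most $\e^{-\gamma r}$, by \eqref{CTres}. Moreover $\E\norm{G_U\delta_x}^{2s}\le C\abs U^{2k}$, by \eqref{reduce} and \eqref{apriori}. The Cauchy--Schwarz inequality and \eqref{LD} give \eqref{escape}.

Suppose that $U$ is not connected. Let $J$ be the component containing $u$, and let $J'=U\setminus J$. Then $H_U=H_J+H_{J'}$, and
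\[
\cN_uG_U(z)\delta_x=\sum_\nu\cN_uG_J(z-\nu)\delta_{x\cap J}\otimes P_\nu^{J'}\delta_{x\cap J'}.
\]
The sum runs over the eigenvalues of $H_{J'}$ in the sector of $x\cap J'\ne\emptyset$, so $\nu\ge\Theta_0$. Its terms are orthogonal, and its norm is at most $\max_\nu\|\cN_uG_J(z-\nu)P_+\up{[u]_{r-1}}\|$. For $\nu\ge E+1$ the last norm is at most $\e^{-\gamma(r-1)}$. There are at most $\abs U^{2k}$ other eigenvalues, and they are independent of $\omega_J$. Conditioning on $\omega_{J'}$ and applying $\cG(E-\Theta_0)$ to each of them, we get \eqref{escape}.

Let $\psi=G_U\delta_x$. If $\psi(y)\ne0$, then $y\subset U$, and $y$ has as many particles as $x$ in each component of $U$. Each component then meets $y$ and has at most $2kr$ sites outside $y$. This forces $d_H(x,y)\le2kr$, which is false. So $\psi(y)=0$.

By \eqref{leak}, $G_\La\delta_x=\psi-G_\La\xi$, where $\xi$ is supported on $\cA=\set{w:\ w\subset[x]_{r+1}}$. Hence
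\[
\abs{G_\La(x,y)}\le\norm{\chi_\cA G_\La\delta_y}\sum_{u\in\partial U}\norm{\cN_uG_U\delta_x}.
\]
By \eqref{reduce}, \eqref{apriori} and \eqref{count}, $\E\norm{\chi_\cA G_\La\delta_y}^s\le Kr^{2k}$. The Cauchy--Schwarz inequality gives $\E\abs{G_\La(x,y)}^{s/2}\le K\e^{-cr}$. A second application, with $\E\abs{G_\La(x,y)}^{3s/2}\le C$, completes the proof.
\end{proof}

\begin{lemma}\label{lemflux}
There is $\kappa\in(0,1]$, independent of $N$, such that for $x\in\cX$, $u\in\La$ and $0\le R\le\dist(u,x)$,
\begin{equation}\label{flux}
b_\La(x,u)\le K\e^{-\kappa R}+C\sum_{y\in\cY}\e^{-\kappa\dist(u,y)}g_\La(x,y),
\end{equation}
where $\cY=\set{y\in\cX:\ \dist(u,y)+\max\set{\diam x,\diam y}<R}$. In particular, $b_\La(x,u)\le K$ for all $u\in\La$.
\end{lemma}

\begin{proof}
From \eqref{reduce} with $\cA=\set{w:\ u\in w}$ we get
\[
b_\La(x,u)\le\e^{-\gamma sR}+C\sum_{y\in\cX}\e^{-\gamma s\dist(u,y)}g_\La(x,y).
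\]
By Lemma~\ref{lemwide} and symmetry, the term indexed by $y$ is at most $K\e^{-cq(y)}$, where
\[
q(y)=\dist(u,y)+\min\set{d_H(x,y),\max\set{\diam x,\diam y}}.
\]
If $q(y)\le n$, then $y\subset[x]_n$ or $y\subset[u]_n$. There are at most $K(1+n)^{2k}$ such $y$, so the terms with $q(y)\ge R$ contribute at most $K\e^{-\kappa R}$ for a suitable $\kappa\le\gamma s$. Since $\dist(u,y)+d_H(x,y)\ge\dist(u,x)\ge R$, every $y$ with $q(y)<R$ belongs to $\cY$. The last assertion is the case $R=0$.
\end{proof}

\subsection{Decay without a rate}

We first describe a cut at a single site. Let $j\in\La$ with $j>\max x$, and put $\La_-=\La\cap(-\infty,j)$ and $\La_+=\La\cap(j,\infty)$. By \eqref{leak},
\begin{equation}\label{cut}
G_\La\delta_x=G_{\La_-}\delta_x-G_\La\xi,\qquad\norm\xi\le\norm{\cN_{j-1}G_{\La_-}\delta_x}.
\end{equation}
Here $\xi\in\Ran\cN_j$ is a real vector that depends only on $(\omega_i)_{i<j}$. Since $G_\La$ is a symmetric matrix and $\cN_jG_{\La_-}\delta_x=0$, two uses of \eqref{cut} give
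\begin{equation}\label{cutdiag}
G_\La(x,x)=G_{\La_-}(x,x)+\scal{\xi,G_\La\xi}.
\end{equation}
This identity also holds for complex values of $\omega_i$, $i\ge j$, whenever $G_\La$ exists.

If $\min y>j$, let $\xi'$ be the analogous vector for $y$ and $\La_+$. The same computation gives $G_\La(x,y)=\scal{\xi,G_\La\xi'}$. We average over $\omega_j$ by \eqref{apriori} and use the independence of $\xi$ and $\xi'$, to get
\begin{equation}\label{factor}
g_\La(x,y)\le C\,b_{\La_-}(x,j-1)\,b_{\La_+}(y,j+1)\quad\text{if }\max x<j<\min y.
\end{equation}

\begin{lemma}\label{lemsoft}
Fix $N$. As $n\to\infty$, we have $g_\La(x,y)\to0$ uniformly in $L$, $\La$, $z\le E$ and $x,y\in\cX$ with $\abs{\max x-\max y}>n$.
\end{lemma}

\begin{proof}
Let $n\in\N$. By symmetry we may assume $u:=\max y>\max x+n$.

We will give $\omega_u$, and later a second variable, values in the open lower half-plane. Almost surely $H_\La-z$ is invertible for all such values. Indeed, a null vector $\psi$ satisfies $\Ima\scal{\psi,H_\La\psi}=0$. It is therefore annihilated by the number operators of the modified sites, and is a null vector for the original real field as well.

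Let $\tilde G$ be $G_\La$ with $\omega_u$ replaced by $-i$, and put
\[
Z=\exp\big(i\tilde G(x,x)\big),\qquad\eta=\|\cN_u\tilde G\delta_x\|.
\]
Since $\Ima\tilde G(x,x)=\lambda\eta^2$, we have $\abs Z=\e^{-\lambda\eta^2}\le1$. Let $Z_j$ be the average of $Z$ over $(\omega_i)_{i>j}$. The increments of this martingale are orthogonal. So there is a nonrandom $j$ with
\begin{equation}\label{quiet}
\max x<j\le\max x+n,\qquad\E\abs{Z_j-Z_{j-1}}^2\le\tfrac1n.
\end{equation}

Fix $(\omega_i)_{i<j}$ outside a null set, and regard $Z_j$ as a function of $\omega_j=\zeta$. For $\Ima\zeta<0$ we still have $\Ima\tilde G(x,x)\ge0$. Hence
\[
h(\zeta)=\tfrac12\pa{Z_j(\zeta)-Z_{j-1}}
\]
is holomorphic in the lower half-plane, and $\abs h\le1$. By dominated convergence, its boundary values agree almost everywhere with its values for real $\omega_j$.

Let $M\ge1$ and $\theta=(2\pi M\norm\rho_\infty)^{-1}\le1$. The Poisson kernel at $-iM$ is at least $\theta\rho$. As $\log\abs h$ is subharmonic and nonpositive,
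\[
\log\abs{h(-iM)}\le\theta\int\log\abs h\,\d\mu\le\tfrac\theta2\log\int\abs h^2\d\mu.
\]
Jensen's inequality and \eqref{quiet} yield
\begin{equation}\label{twoconst}
\E\abs{Z_j(-iM)-Z_{j-1}}\le2n^{-\theta/2}.
\end{equation}

Now let $\omega_j=-iM$. Since $\xi\in\Ran\cN_j$,
\[
\norm\xi^2\Ima\langle\xi,\tilde G\xi\rangle\ge\lambda M\norm\xi^2\|\cN_j\tilde G\xi\|^2\ge\lambda M|\langle\xi,\tilde G\xi\rangle|^2.
\]
By \eqref{cutdiag}, $\tilde G(x,x)$ differs from the real number $G_{\La_-}(x,x)$ by at most $\norm\xi^2/(\lambda M)$. Both $G_{\La_-}(x,x)$ and $\xi$ depend only on $(\omega_i)_{i<j}$. The map $w\mapsto\e^{iw}$ is $1$-Lipschitz on the closed upper half-plane, so
\[
1-\abs{Z_j(-iM)}\le\min\set{1,\norm\xi^2/(\lambda M)}\le\norm\xi^s(\lambda M)^{-s/2}.
\]
Lemma~\ref{lemflux} gives $\E\norm\xi^s\le b_{\La_-}(x,j-1)\le K$. Together with \eqref{twoconst}, this shows
\[
1-\E\,\e^{-\lambda\eta^2}=1-\E\abs Z\le1-\E\abs{Z_{j-1}}\le KM^{-s/2}+2n^{-\theta/2}.
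\]
Letting $n\to\infty$ and then $M\to\infty$, we see that $\eta\to0$ in probability, with the required uniformity.

Finally we restore $\omega_u$. Since $u\in y$, the resolvent identity reads
\[
G_\La(y,x)=\langle\delta_y,\cN_u\tilde G\delta_x\rangle-\lambda(\omega_u+i)\langle\delta_y,G_\La\cN_u\tilde G\delta_x\rangle.
\]
The vector $\cN_u\tilde G\delta_x$ is independent of $\omega_u$, so $\E_{\set u}\abs{G_\La(y,x)}^s\le C\eta^s$ by \eqref{apriori}. Using also $\E\abs{G_\La(y,x)}^{2s}\le C$, we obtain $g_\La(x,y)\le C\eps^s+C\,\PP\set{\eta>\eps}^{1/2}$ for every $\eps>0$.
\end{proof}

\subsection{Exponential decay}

\begin{lemma}\label{lemexp}
For $x\in\cX$ and $u\in\La$ we have $b_\La(x,u)\le K\e^{-c\dist(u,x)}$.
\end{lemma}

\begin{proof}
For real $n\ge0$, let $B(n)$ be the supremum of $b_\La(x,u)$ over $L$, $\La$, $z\le E$, $x\in\cX$ and $u\in\La$ such that
\[
\min_{i\in x}\abs{u-i}\ge\tfrac n2,\qquad\max_{i\in x}\abs{u-i}\ge n.
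\]
The function $B$ is nonincreasing. We claim that, for some $K_0=CN^p\ge1$,
\begin{align}
&B(n)\le K_0\e^{-\kappa R}\quad\text{for }0\le R\le\min\set{N-1,\tfrac n2},\label{B1}\\
&\lim_{n\to\infty}B(n)=0\quad\text{for each }N,\label{B2}
\end{align}
and that, for $1\le R\le\frac n{12}$,
\begin{equation}\label{B3}
B(n)\le K_0\e^{-\kappa R}+K_0R^{2k}\sup_{0\le t\le R}\e^{-\kappa t}B\pa{\tfrac{n-t}2-2}^2.
\end{equation}

All three follow from \eqref{flux}. For \eqref{B1}, note that $\diam x\ge N-1$, so $\cY=\emptyset$. In general the elements of $\cY$ lie in $[u]_R$. Thus $\abs\cY\le(2R+1)^{2k}$, and $\abs{\max x-\max y}\ge\frac n2-R$ for $y\in\cY$. Lemma~\ref{lemsoft} gives $\limsup_nB(n)\le K\e^{-\kappa R}$ for every $R$, which is \eqref{B2}.

For \eqref{B3}, let $y\in\cY$ and $t=\dist(u,y)$. Both $x$ and $y$ have diameter less than $R$, and $x$ lies on one side of $u$, say the left. Then $\max y-\min x\ge n-t$. Put
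\[
j=\lfloor\tfrac12(\min x+\max y)\rfloor,\qquad n'=\tfrac{n-t}2-2,
\]
and note that $\frac n2\ge n'\ge\frac n4\ge3R$. Both $j-1-\min x$ and $\max y-j-1$ are at least $n'$. Both $j-1-\max x$ and $\min y-j-1$ are at least $n'-R\ge n'/2$. So \eqref{factor} gives $g_\La(x,y)\le CB(n')^2$, and \eqref{B3} follows.

To solve the recursion, let
\[
w(R)=\pa{6\cdot4^{4k}K_0}^{-1}R^{-2k}\e^{-\kappa R/2}.
\]
There is $R_0=C(1+\log N)\ge1$ such that $K_0\e^{-\kappa R}\le\frac12w(R)$ for $R\ge R_0$. Choose $\vartheta\in(0,\frac1{12}]$ with
\[
B\pa{\tfrac{R_0}{4\vartheta}}\le w(R_0).
\]
This is possible for each $N$, by \eqref{B2}. By \eqref{B1}, $\vartheta=\frac1{12}$ will do when $R_0\le N-1$, which is the case for all but finitely many $N$. Hence $\vartheta$ can be chosen independently of $N$.

We show that $B(n)\le w(\vartheta n)$ whenever $\vartheta n\ge R_0/4$. For $\vartheta n\le R_0$ this follows from monotonicity. For larger $n$ we argue by induction over dyadic ranges, using \eqref{B3} with $R=\vartheta n$. The induction hypothesis applies to $n'\in[\frac n4,\frac n2]$. Since $\vartheta n'\ge\frac R4$ and $\vartheta n'\ge\frac R2-t-1$,
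\[
K_0R^{2k}\e^{-\kappa t}w(\vartheta n')^2\le\tfrac16\e^\kappa w(R)\le\tfrac12w(R).
\]
So $B(n)\le w(R)$, as required.

As $B\le K_0$, we conclude that $B(n)\le K_0\e^{\kappa R_0/2}\e^{-\kappa\vartheta n/2}\le K\e^{-cn}$ for all $n$. Finally, $b_\La(x,u)\le B(\dist(u,x))$.
\end{proof}

We can now close the induction. By \eqref{Ghat} and $G_\La=\hat G+(E+1)G_\La\chi_\cX\hat G$, in the $N$-particle sector
\[
\norm{\cN_uG_\La P_+\up{[u]_r}}\le\e^{-\gamma r}+C\sum_{x\in\cX}\norm{\cN_uG_\La\delta_x}\e^{-\gamma(r-\dist(u,x))_+}.
\]
By Lemma~\ref{lemexp} the $s$-th moment is at most $K\abs\La^{2k}\e^{-cr}$. Summing over $N\le\abs\La$ gives $\cG(E)$. Therefore $\cG(E)$ and Lemma~\ref{lemexp} hold for every $E>-1$.

\subsection{Eigenfunction correlators}

Let $E\ge0$, and put
\[
Q(x,y)=\sum_{\nu\le E}\norm{P^\La_\nu\delta_x}\norm{P^\La_\nu\delta_y}.
\]

\begin{lemma}\label{lemQ}
For $x,y\in\cX$ with $N$ particles, $\E\,Q(x,y)\le K\e^{-cd_H(x,y)}$.
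\end{lemma}

\begin{proof}
By symmetry we may assume that some $u\in y$ has $\dist(u,x)=d_H(x,y)$. Replace $\omega_u$ by an independent copy $\omega_u'$, obtaining operators $H'_\La$ and $G'_\La$. Put $\alpha(z)=\lambda\cN_uG'_\La(z)\delta_x$. Whenever $\alpha(\nu)$ is defined,
\[
P_\nu\delta_x=P_\nu(H'_\La-\nu)G'_\La(\nu)\delta_x=(\omega_u'-\omega_u)P_\nu\alpha(\nu).
\]
Let $I$ be the set of $z\in[0,E]$ at which $\alpha(z)$ is defined and has norm at most one. Neither $\alpha$ nor $I$ depends on $\omega_u$. By the Cauchy--Schwarz inequality,
\[
Q(x,y)\le\Big(\sum_{\nu\in I}\norm{P_\nu\alpha(\nu)}^2\Big)^{1/2}+\Big(\sum_{\nu\in[0,E]\setminus I}\norm{P_\nu\delta_y}^2\Big)^{1/2}.
\]
By \eqref{specav}, the $\omega_u$-average of each of the two sums is at most $C\int_0^E\norm{\alpha(z)}^s\d z$. Jensen's inequality and Lemma~\ref{lemexp} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmloc}]
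In the $N$-particle sector we have $P_\nu=(E+1)\hat G(\nu)\chi_\cX P_\nu$ for $\nu\le E$. Using this identity, its adjoint and \eqref{Ghat}, we get
\begin{equation}\label{traceQ}
\sum_{\nu\le E}\norm{\chi_\cA P_\nu\chi_{\cA'}}_1\le C\sum_{x,y\in\cX}\e^{-\gamma d_H(x,\cA)-\gamma d_H(y,\cA')}Q(x,y).
\end{equation}
By Lemma~\ref{lemQ} and the triangle inequality, the expectation is at most $K\abs\La^{4k}\e^{-cd_H(\cA,\cA')}$. Take $\chi_\cA=\cN_u$ and $\chi_{\cA'}=P_+\up{[u]_r}$, and sum over $N\le\abs\La$. This proves \eqref{QL}.

Given $N$, take $E=(2+\lambda)N+2\beta$. This exceeds the norm of $H\up L$ in the $N$-particle sector, and $k\ge N$. Lemma~\ref{lemQ} then gives \eqref{dynN} with $H\up L$ in place of $H$. Strong convergence and Fatou's lemma give \eqref{dynN} itself. Its right-hand side is summable in $y$. So almost surely every orbit $\set{\e^{-itH}\delta_x}_{t\in\R}$ is relatively compact, and the spectrum is pure point by the RAGE theorem \cite[Chapter 2]{AWbook}.
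\end{proof}

\section{Droplet localization}\label{secDL}

In this section $E=2\Theta_0$, $\La=[-L,L]$ and $P=P^\La_{\le E}$.

\begin{lemma}\label{lemdrop}
For $x\in\cX$ we have $\E\norm{P\delta_x}\le C\e^{-c\diam x}$.
\end{lemma}

\begin{proof}
We may assume $r=\lfloor\frac1{8k}\diam x\rfloor\ge1$. Let $U=[x]_r$, so $\abs U\le Cr$, and let $\phi_t=\e^{-t(H_U-E)}\delta_x$. Differentiate $P\e^{t(H_\La-E)}\phi_t$, using \eqref{leak} and $\|P\e^{t(H_\La-E)}\|\le1$. If $\phi_t\to0$ as $t\to\infty$, this gives
\begin{equation}\label{dropint}
\norm{P\delta_x}\le\sum_{u\in\partial U}\int_0^\infty\norm{\cN_u\phi_t}\d t.
\end{equation}
By \eqref{heat}, $\norm{\cN_u\phi_t}\le\e^{Et-\gamma(r-1)}$. Note also that
\[
\int_0^\infty\min\set{\e^{Et-\gamma(r-1)},\e^{-\Theta_0t}}\d t\le C\e^{-cr}.
\]

If $U$ is connected, then $\abs x\ge r$, as in Lemma~\ref{lemwide}. On $\cE(U,r)$ we have $\norm{\phi_t}\le\e^{-t}\le\e^{-\Theta_0t}$. The claim follows from \eqref{dropint} and \eqref{LD}.

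Otherwise, let $J$ be a component of $U$ and $J'=U\setminus J$. Then
\[
\phi_t=\e^{-t(H_J-\Theta_0)}\delta_{x\cap J}\otimes\e^{-t(H_{J'}-\Theta_0)}\delta_{x\cap J'}.
\]
By \eqref{lower}, the first factor has norm at most one. The second has norm at most $\e^{-qt}$, where $q=\lambda\min_{i\in U}\omega_i$. In particular $\phi_t\to0$ almost surely. For $u\in\partial U\cap J$ we split the spectrum of $H_J$ at $E$, and find
\[
\norm{\cN_u\phi_t}\le\eps_u\e^{-qt}+\e^{-\Theta_0t},\qquad\eps_u=\sum_{\nu\le E}\norm{\cN_uP^J_\nu P_+\up{[u]_{r-1}}}.
\]
Thus $\norm{P\delta_x}\le C\e^{-cr}+q^{-1}\sum_u\eps_u$. By \eqref{QL}, $\E\sum_u\eps_u\le C\e^{-2c_1r}$ for some $c_1>0$. Also $\PP\set{q<\e^{-c_1r}}\le Cr\e^{-c_1r}$, because $\rho$ is bounded. Since $\norm{P\delta_x}\le1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDL}]
Let $x,y\in\cX$ have $N$ particles. We have $Q(x,y)\le\norm{P\delta_x}$, $N\le1+\diam x$ and $\diam(x\cup y)\le\diam x+2d_H(x,y)$. The geometric mean of the bounds in Lemmas~\ref{lemQ} and~\ref{lemdrop} therefore gives
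\[
\E\,Q(x,y)\le C\e^{-c\diam(x\cup y)}.
\]
Insert this in \eqref{traceQ} and sum over the sectors. With $n(x,y)=\dist(i,x)+\diam(x\cup y)+\dist(j,y)$, we get
\[
\E\sum_{\nu\le2\Theta_0}\norm{\cN_iP_\nu\cN_j}_1\le C\sum_{x,y\in\cX}\e^{-c\,n(x,y)}.
\]
We always have $n(x,y)\ge\abs{i-j}$. If $n(x,y)\le n$ then $x,y\subset[i]_n$, which leaves at most $(2n+1)^{4k}$ pairs. So the sum is at most $C\e^{-m\abs{i-j}}$ for some $m>0$, and Property DL follows.
\end{proof}

\section{Slow spreading of information}\label{seccone}

In this section $L=\infty$ is allowed. Fix $T\ge0$ and an integer scale $r\ge1$. For random operators, which may depend on $t$, we write
\[
A\approx B\quad\text{if}\quad\E\Big(\sup_{\abs t\le T}\norm{A-B}\Big)\le C(1+T)^p\e^{-cr}.
\]
The constants must be independent of $r$, $T$, $L$, and of the intervals, sites and observables involved. The relation is preserved by sums, adjoints, multiplication by uniformly bounded operators, and integration from $0$ to $t$. In each implication below, the constants in the conclusion depend only on those in the hypothesis, on $E$ and on the model. The number of steps is bounded in terms of $E$ and $\Delta$.

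The next three lemmas concern an interval $\La\subset[-L,L]$. Neighborhoods and boundaries are taken in $\La$, and the spins outside $\La$ are spectators. The letters $\Phi,\Psi$ denote random contractions on $\cH_{[-L,L]}$ that do not depend on $t$. We say that
\begin{itemize}
\item $\Psi$ is \emph{$j$-empty at $S$} if $P_-\up{[S]_{jr}}\Psi\approx0$;
\item $\Psi$ has \emph{energy at most $E$ in $J$} if $P^J_{\le E}\Psi\approx\Psi$.
\end{itemize}
For an interval $J\subset\La$, let $\tau^J_t$ be the evolution generated by $H_J$, and let $\Gamma_J=H_\La-H_J-H_{\La\setminus J}$. Then $\norm{\Gamma_J}\le2$ and $\Gamma_J=\Gamma_JP_-\up{[\partial J]_1}$. Let $F_E$ be the function of Lemma~\ref{lemBern} with $M=\lceil\gamma r/2\rceil$, so that $M3^M\e^{-\gamma r}\le C\e^{-cr}$.

\begin{lemma}\label{lemfilter}
Let $J\subset\La$ be an interval.
\begin{enumerate}[\rm(i)]
\item $F_E(H_J)\Psi$ has energy at most $E+1$ in $J$. If $\Psi$ has energy at most $E$ in $J$, then $F_E(H_J)\Psi\approx\Psi$.
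\item If $\Psi$ is $(j+1)$-empty at $S$, then $F_E(H_J)\Psi$ is $j$-empty at $S$.
\item If $\Psi$ has energy at most $E$ in $\La$ and is $1$-empty at $\partial J$, then it has energy at most $E+1$ in $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from Lemma~\ref{lemBern}. By \eqref{heat},
\[
\norm{P_-\up{[S]_{jr}}F_E(H_J)P_+\up{[S]_{(j+1)r}}}\le3^M\e^{-\gamma r},
\]
which gives (ii). For (iii), let $H'=H_J+H_{\La\setminus J}$ and $P_+=P_+\up{[\partial J]_r}$. Duhamel's formula and \eqref{heat} give $\|(\e^{-tH_\La}-\e^{-tH'})P_+\|\le2t\e^{-\gamma(r-1)}$ for $t\ge0$. Hence
\[
\Psi\approx F_E(H_\La)P_+\Psi\approx F_E(H')P_+\Psi.
\]
Since $H_{\La\setminus J}\ge0$ commutes with $H_J$, we have $\|(1-P^J_{\le E+1})F_E(H')\|\le\e^{-cr}$.
\end{proof}

\begin{lemma}\label{lemsplit}
Fix $n$. Let $B_1,\dots,B_n\subset\La$ have at most $Cr$ sites each, and mutual distances at least $3r$. For $\sigma\subset\set{1,\dots,n}$ put
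\[
\Pi_\sigma=\prod_{a\in\sigma}P_-\up{B_a}\prod_{a\notin\sigma}P_+\up{B_a},\qquad\Psi_\sigma=F_E(H_\La)\Pi_\sigma\Psi.
\]
If $\Psi$ has energy at most $E$ in $\La$, then $\Psi\approx\sum_{\abs\sigma\le k}\Psi_\sigma$.
\end{lemma}

\begin{proof}
We have $\Psi\approx F_E(H_\La)\Psi=\sum_\sigma\Psi_\sigma$. So it suffices to show that $\Pi_\sigma P^\La_{\le E}\approx0$ for $\abs\sigma>k$. The function
\[
f(x)=\min_{a\in\sigma}\pa{r-\dist(B_a,x)}_+
\]
is admissible, and equals $r$ on the range of $\Pi_\sigma$. Suppose $f(x)>0$ and $W(x)\le k$. Then one cluster of $x$ is at distance less than $r$ from two different sets $B_a$. Hence $x$ contains $r$ consecutive sites of $S=\bigcup_a[B_a]_{2r}$. On $\cE(S,r)$ this implies $\lambda V(x)\ge E+1$.

On that event, then, $f$ vanishes on $\cB=\set{\frac12\Theta_0W+\lambda V<E+1}$, and \eqref{CTproj} gives $\|\Pi_\sigma P^\La_{\le E}\|\le(E+1)\e^{-\gamma r}$. As $\abs S\le Cr^2$, the lemma follows from \eqref{LD}.
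\end{proof}

We will use the following form of the Lieb--Robinson bound \cite[Theorem 3.4]{NSY}. There is $v<\infty$ such that, for all $\omega\in[0,1]^\Z$,
\begin{equation}\label{LR}
\norm{\tau_t^\La(\cN_u)-\tau_t^{[u]_d}(\cN_u)}\le C\e^{-c(d-v\abs t)}.
\end{equation}
The case of infinite $\La$ follows by taking strong limits.

\begin{lemma}\label{lempersist}
Let $J\subset\La$ be an interval, and let $X$ be supported in $J$ with $\norm X\le1$. If $\Phi$ and $\Psi$ have energy at most $E$ in $\La$ and are $3$-empty at $\partial J$, then
\[
\Phi^*\tau_t^\La(X)\Psi\approx\Phi^*\tau_t^J(X)\Psi.
\]
\end{lemma}

\begin{proof}
Let $u\in[\partial J]_1$, so $\Psi$ is $2$-empty at $u$. Apply Lemma~\ref{lemsplit} with
\[
n=k+1,\qquad U_a=[u]_{\lceil vT\rceil+7ar},\qquad B_a=[\partial U_a]_{2r}.
\]
Given $\sigma$ with $\abs\sigma\le k$, choose $a\notin\sigma$. By Lemma~\ref{lemfilter}, $\Psi_\sigma$ is $1$-empty at $u$ and at $\partial U_a$, and has energy at most $E+1$ in $\La$. It therefore has energy at most $E+2$ in $U_a$. Using \eqref{LR}, and then \eqref{QL} at energy $E+2$, we get
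\[
\tau^\La_t(\cN_u)\Psi_\sigma\approx\tau_t^{U_a}(\cN_u)P^{U_a}_{\le E+2}P_+\up{[u]_r}\Psi_\sigma\approx0.
\]
The volume factor in \eqref{QL} is harmless, because $\abs{U_a}\le C(T+r)$.

Summing over $\sigma$ gives $\cN_u\e^{-itH_\La}\Psi\approx0$ for each of the at most six sites $u\in[\partial J]_1$. Hence $\Gamma_J\e^{-itH_\La}\Psi\approx0$. By Duhamel's formula, $\e^{-itH_\La}\Psi\approx\e^{-it(H_J+H_{\La\setminus J})}\Psi$. The same holds for $\Phi$, and $X$ commutes with $\e^{itH_{\La\setminus J}}$.
\end{proof}

A low energy state has empty regions near $\cS_X$, but their position depends on the state. The recursion \eqref{Yrec} produces one observable that is correct for all positions.

\begin{proof}[Proof of Theorem~\ref{thmcone}]
Let $\norm X=1$ and $\La=[-L,L]$. Put $n=2k+1$, $D=2n+9$ and $r=\lfloor\ell/(nD)\rfloor$. If $r=0$ we take $X_\ell(t)=0$. Otherwise, for $1\le a\le n$ let
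\[
J_a=[\cS_X]_{aDr},\qquad E_a=E+2(n+1-a),\qquad F\up a=F_{E_a}(H_{J_a}).
\]
Define $Y_0=0$ and
\begin{equation}\label{Yrec}
Y_a=Y_{a-1}+F\up a\pa{\tau_t^{J_a}(X)-Y_{a-1}}F\up a.
\end{equation}
Then $X_\ell(t):=Y_n$ is supported in $[\cS_X]_\ell$, and $\norm{Y_a}\le2^a$.

Let $1\le a\le b\le n$. Suppose that $\Phi,\Psi$ have energy at most $E_a$ in $J_a$ and are $(3+b-a)$-empty at $\partial J_a$. We claim that
\begin{equation}\label{claim}
\Phi^*Y_b\Psi\approx\Phi^*\tau_t^{J_a}(X)\Psi.
\end{equation}
For $b=a$ this follows from $F\up a\Phi\approx\Phi$ and $F\up a\Psi\approx\Psi$.

Let $b>a$, and assume the claim for $b-1$. The operators $\Phi'=F\up b\Phi$ and $\Psi'=F\up b\Psi$ are $(2+b-a)$-empty at $\partial J_a$, and have energy at most $E_b+1$ in $J_b$. By Lemma~\ref{lemfilter}(iii), applied in $J_b$, they have energy at most $E_b+2\le E_a$ in $J_a$. Lemma~\ref{lempersist}, applied in $J_b$, and the induction hypothesis give
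\[
(\Phi')^*\tau_t^{J_b}(X)\Psi'\approx(\Phi')^*\tau_t^{J_a}(X)\Psi'\approx(\Phi')^*Y_{b-1}\Psi'.
\]
By \eqref{Yrec}, $\Phi^*Y_b\Psi\approx\Phi^*Y_{b-1}\Psi$. A second use of the induction hypothesis proves \eqref{claim}.

Now apply Lemma~\ref{lemsplit} to $\Psi=P^\La_{\le E}$, with $B_a=[\partial J_a]_{(n+3)r}$. If $\abs\sigma,\abs{\sigma'}\le k$, there is $a\notin\sigma\cup\sigma'$. Both $\Psi_\sigma$ and $\Psi_{\sigma'}$ are $(n+2)$-empty at $\partial J_a$. They have energy at most $E+1$ in $\La$, and hence at most $E+2\le E_a$ in $J_a$. By \eqref{claim} and Lemma~\ref{lempersist},
\[
\Psi_{\sigma'}^*Y_n\Psi_\sigma\approx\Psi_{\sigma'}^*\tau_t^{J_a}(X)\Psi_\sigma\approx\Psi_{\sigma'}^*\tau_t(X)\Psi_\sigma.
\]
Summing over $\sigma$ and $\sigma'$, we bound the left-hand side of \eqref{cone} by $C(1+T)^p\e^{-c\ell}$, where we may take $p\ge1$. It is also at most $2^n+1$. Since $\min\set{1,y}\le y^{1/p}$, we obtain \eqref{cone} with $m=c/p$.
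\end{proof}

\section{Optimality of the non-spreading window}\label{secopt}

In the one-particle sector, $H\up L$ is the Jacobi matrix with diagonal entries $v_i$ and off-diagonal entries $-\frac1{2\Delta}$. Its eigenvalues are simple. Fix a real orthonormal eigenbasis, and denote its elements by $\varphi,\zeta$ and their eigenvalues by $E_\varphi,E_\zeta$.

In the two-particle sector $H\up L$ equals $H_2=H_2^0-\Pi$, where $\Pi$ projects onto the configurations $\set{i,i+1}$. The free fermion operator $H_2^0$ has an orthonormal eigenbasis given by
\[
(\varphi\wedge\zeta)(\set{i,j})=\varphi(i)\zeta(j)-\varphi(j)\zeta(i),\qquad i<j,
\]
with one vector for each unordered pair $\varphi\ne\zeta$. The eigenvalues are $E_\varphi+E_\zeta$.

\begin{lemma}\label{lemshift}
Almost surely, $H_2$ and $H_2^0$ have no common eigenvalue.
\end{lemma}

\begin{proof}
The resultant of their characteristic polynomials is a polynomial in $\omega$. It suffices to find one real $\omega$ at which it does not vanish. Take $\omega_j=M2^j$. For large $M$ the eigenvalues of $H_2^0$ are simple and more than $2$ apart.

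For $0\le t\le1$, the $n$-th eigenvalue $e_n(t)$ of $H_2^0-t\Pi$ is then simple, analytic and nonincreasing in $t$, and within $1$ of $e_n(0)$. Also $e_n'(0)=-\norm{\Pi(\varphi\wedge\zeta)}^2$ for some $\varphi\ne\zeta$. The eigenvalue equations at the site $-L$ give
\[
(\varphi\wedge\zeta)(\set{-L,-L+1})=2\Delta(E_\varphi-E_\zeta)\varphi(-L)\zeta(-L)\ne0.
\]
Hence $e_n(0)-1\le e_n(1)<e_n(0)$, and $e_n(1)$ is not an eigenvalue of $H_2^0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmopt}]
Fix $E'$ with $\Theta_0<E'<E/2$, and let $\cF$ be the set of basis vectors $\varphi$ with $E_\varphi\le E'$. Since $0\in\supp\mu$, the point $\Theta_0$ lies in the almost sure spectrum of the one-particle Anderson model on $\Z$. That spectrum is the support of the density of states measure \cite[Chapter 3]{AWbook}. Consequently $\abs\cF\to\infty$ almost surely as $L\to\infty$, and
\[
\liminf_{L\to\infty}\E\sum_{\zeta\in\cF}\zeta(0)^2>0.
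\]
Lemma~\ref{lemQ} with $N=1$ says that $\E\sum_{\zeta\in\cF}\abs{\zeta(i)\zeta(j)}\le C\e^{-c\abs{i-j}}$. Let $\zeta_\pm$ be the restriction of $\zeta$ to $\set{\pm j>0}$. Summing over $i$ and $j$, we get
\begin{equation}\label{onepart}
\E\sum_{\zeta\in\cF}\abs{\zeta(0)}\le C,\qquad\E\sum_{\zeta\in\cF}\norm{\zeta_-}\norm{\zeta_+}\le C.
\end{equation}

Let $\varphi\in\cF$ maximize $\abs{\varphi(0)}$, with $\varphi=0$ if $\cF$ is empty. Since $\sum_{\cF}\zeta(0)^2\le1$, this sum is at most $(\abs{\varphi(0)}\sum_\cF\abs{\zeta(0)})^{1/2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{phi0}
\liminf_{L\to\infty}\E\abs{\varphi(0)}\ge2c,
\end{equation}
with $c>0$ independent of $\ell$ and $A$.

Let $S=[-\ell,\ell]$. On the event $\abs\cF\ge2$, whose probability tends to one, choose $\zeta\in\cF\setminus\set\varphi$ minimizing
\[
\norm{\chi_S\zeta}^2+\norm{\Pi(\varphi\wedge\zeta)}^2+\norm{\zeta_-}\norm{\zeta_+}.
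\]
Summed over $\zeta\in\cF$, the first term gives at most $2\ell+1$ and the second at most $2$, by Bessel's inequality. The third is controlled by \eqref{onepart}. So the minimum is $o(1)$. Here and below, $o(1)$ denotes a quantity that tends to zero in probability as $L\to\infty$, uniformly in $t$ and $Y$.

It follows that $\zeta=\zeta'+o(1)$, with $\zeta'$ supported on one side of $S$. Put $\phi=\varphi\wedge\zeta$ if this is the right side, and $\phi=-\varphi\wedge\zeta$ otherwise. Let $Y$ be supported in $S$ with $\norm Y\le A$. The two-particle component of $Y\zeta'$ is
\[
\sum_{i\in S}\sum_{j\notin S}\scal{\delta_{\set i},Y\psi_0}\zeta'(j)\,\delta_{\set{i,j}},
\]
and therefore
\begin{equation}\label{blind}
\scal{\phi,Y\zeta}=\scal{\varphi,Y\psi_0}+o(1).
\end{equation}
The vectors $\psi_0,\varphi,\zeta$ lie in $\Ran P_{\le E}$. Moreover $\norm{(H_2-E_\varphi-E_\zeta)\phi}=\norm{\Pi\phi}=o(1)$ and $E_\varphi+E_\zeta\le2E'<E$, so $P_{\le E}\phi=\phi+o(1)$.

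Let $\eps$ be the random variable inside the expectation in \eqref{opt}. Given $t$, choose $Y$ attaining the infimum. Then
\begin{align*}
\abs{\scal{\varphi,Y\psi_0}-\e^{itE_\varphi}\varphi(0)}&\le\eps,\\
\big|\scal{\phi,Y\zeta}-\langle\phi,\e^{it(H\up L-E_\zeta)}\sigma_0^x\zeta\rangle\big|&\le\eps+o(1).
\end{align*}
Combining these with \eqref{blind}, we obtain
\[
\big|\varphi(0)-\langle\phi,\e^{it(H\up L-E_\varphi-E_\zeta)}\sigma_0^x\zeta\rangle\big|\le2\eps+o(1)\quad\text{for all }t\in\R.
\]
By Lemma~\ref{lemshift}, the long time average of the inner product is zero. Hence $\abs{\varphi(0)}\le2\eps+o(1)$. As $\abs{\varphi(0)}\le1$, this and \eqref{phi0} give $\liminf_L\E\,\eps\ge c$.
\end{proof}

\appendix

\section{A filter function}\label{appfilter}

The filter used in Section~\ref{seccone} is a Bernstein polynomial in $\e^{-v}$.

\begin{lemma}\label{lemBern}
Let $E\ge0$. There is $c>0$ such that, for every $M\in\N$, some function $F_E(v)=\sum_{j=0}^Ma_j\e^{-jv}$ with $\sum_j\abs{a_j}\le3^M$ satisfies $0\le F_E\le1$ on $[0,\infty)$ and
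\[
F_E\ge1-\e^{-cM}\ \text{ on }[0,E],\qquad F_E\le\e^{-cM}\ \text{ on }[E+1,\infty).
\]
\end{lemma}

\begin{proof}
Take
\[
F_E(v)=\sum_{M\e^{-E-1/2}\le j\le M}\binom Mj\e^{-jv}\pa{1-\e^{-v}}^{M-j}.
\]
This is the probability of at least $M\e^{-E-1/2}$ successes in $M$ independent trials with success probability $\e^{-v}$. The pointwise bounds follow from Hoeffding's inequality. Expanding the powers gives $\sum_j\abs{a_j}\le\sum_j\binom Mj2^{M-j}=3^M$.
\end{proof}

\end{document}
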